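# Quasi-Bayes Inference on the Whole Structural Function in Conditional Moment Restriction Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the quasi-Bayes posterior of a nonparametric structural function defined by nonlinear, possibly discontinuous, conditional moment restrictions. Under conditions that leave the form of the prior unrestricted, the entire quasi-posterior is shown to merge in total variation with the exact posterior of a Gaussian linear inverse problem. For Gaussian process priors, credible intervals for irregular functionals and uniform credible bands therefore have at least nominal frequentist coverage. A single quasi-posterior also yields an estimator and a confidence band that attain the minimax sup-norm rate, adapting to unknown smoothness and unknown polynomial ill-posedness. A data-based diagnostic makes the inference uniformly valid without any identification condition. The results cover nonparametric quantile instrumental variables.

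## 1 Introduction

Many structural models in economics describe an unknown function $h_0$ through a restriction
$$\mathbb E[\rho(Y,h_0(X))\mid W]=0. \tag{1}$$
The regressors $X$ are endogenous, $W$ contains instruments, and the known residual $\rho$ may be nonlinear or discontinuous. Kankanala (2025) combines a Gaussian process prior with a quasi-likelihood built from (1). His procedure needs only evaluations of the residual, and it is stable in designs where series estimators are not.

The resulting credible sets have so far been justified only for a class of $\sqrt n$-estimable functionals. That class excludes much of what researchers report: the value of $h_0$ at a point, its slope at a point, and a band around its graph. Kankanala (2025, Section 7.2) leaves open both irregular functionals and non-Gaussian priors. The frequentist literature has a parallel gap. Minimax sup-norm estimators and adaptive bands exist for the linear model, but to our knowledge not for nonlinear restrictions such as quantile IV.

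This paper makes four contributions.

First, the whole quasi-posterior is asymptotically a genuine posterior, that of a Gaussian linear inverse problem with known operator (Theorem 1). The prior need only satisfy a mass condition. In location models, credible intervals for arbitrary functionals are then calibrated on average over the prior, for any prior on the parameter space (Corollary 1).

Second, Gaussian process priors give frequentist coverage for irregular functionals, uniform bands and slightly inflated norm balls (Theorems 2 and 3). Every functional with a finite variance bound is estimated efficiently. A correction computed from the posterior draws gives exact coverage for point evaluation (Corollary 2).

Third, one quasi-posterior delivers sup-norm estimation and honest bands at the minimax rate (Theorem 4). The procedure does not use the smoothness of $h_0$ or the degree of ill-posedness, only bounds on them.

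Fourth, a diagnostic restores validity under weak or failed identification (Theorem 5). For quantile IV, Theorem 6 gives matching lower bounds.

Section 2 describes the model and procedure, Section 3 states the results, and Section 4 concludes. Proofs are in the Appendix.

### 1.1 Literature

Chernozhukov and Hong (2003) introduced quasi-Bayes inference for parametric models, and Belloni and Chernozhukov (2009) allowed the dimension to grow. For linear nonparametric IV, Kato (2013) treats sieve priors and Wang et al. (2021) treat Gaussian priors. Shang and Cheng (2018) and Spokoiny and Panov (2019) obtain Gaussian approximations in total variation for smooth likelihoods. Our criterion is discontinuous, and its operator is estimated from the same data as its noise.

Knapik, van der Vaart and van Zanten (2011) showed that priors rougher than the truth give conservative credible sets when the operator is known and diagonal. Section 3.3 builds on their insight. Section 3.4 uses wavelet thresholding (Donoho and Johnstone, 1994), multiscale credible sets (Castillo and Nickl, 2014; Ray, 2017) and self-similarity (Giné and Nickl, 2010; Szabó, van der Vaart and van Zanten, 2015).

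For nonlinear restrictions, Horowitz and Lee (2007) and Chen and Pouzo (2012) give $L^2$ rates. Chen and Pouzo (2015) give inference on irregular functionals, and Tao (2014) gives sieve-based bands. Chernozhukov, Newey and Santos (2023) and Ai, Chen and Wu (2026) construct tests that allow partial identification. The closest results to Theorem 4 are those of Chen and Christensen (2018) and Chen, Christensen and Kankanala (2025), which concern the linear model. Theorem 5 adapts the two-step idea of Andrews (2018) and the level sets of Stock and Wright (2000).

## 2 Models and Procedures

We observe $n$ independent copies of $(Y,X,W)$ with $X\in[0,1]^d$. Write $\rho_h=\rho(Y,h(X))$, $\rho_0=\rho_{h_0}$ and $m(W,h)=\mathbb E[\rho_h\mid W]$. The Euclidean norm is $|\cdot|$, and $\|\cdot\|_P$ is the $L^2$ norm of a function of $W$. Unless declared fixed, the law $P$ may change with $n$. The results are therefore uniform over classes of laws that satisfy the conditions with common constants.

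**Example 1** (Nonparametric IV). Here $\rho_h=Y-h(X)$.

**Example 2** (Nonparametric quantile IV). Here $\rho_h=\mathbb 1\{Y\le h(X)\}-\tau$ for some $\tau\in(0,1)$.

### 2.1 Framework

Let $(\psi_{jk})$ be a sufficiently regular boundary-corrected orthonormal wavelet basis of $L^2[0,1]^d$. Let $v_{jk}$ be the coefficients of $v$, and let $P_j$ project onto the levels up to $j$. The Sobolev space $\mathbf H^s$ has norm $\|v\|_s^2=\sum 2^{2js}v_{jk}^2$. The parameter space is
$$\mathcal H=\{h:\|h\|_t\le R\},\qquad t>d/2,$$
and it contains $h_0$. The unsubscripted norm $\|\cdot\|$ is either the $L^2$ norm or the sup norm throughout. We set $e=0$ in the first case and $e=d/2$ in the second.

Let $b(W)$ be a vector of instrument functions, and let $\Pi_K$ be the $L^2(P)$ projection onto their span. The moments are $g_h=\rho_h\otimes b(W)\in\mathbb R^K$. Given an estimate $\widehat\Omega$ of $\Omega=\mathbb E[g_{h_0}g_{h_0}']$ and a prior $\mu$ on $\mathcal H$, the quasi-posterior is
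$$d\mu_n(h)\propto e^{-Q(h)/2}\,d\mu(h),\qquad Q(h)=n\,(\mathbb E_ng_h)'\,\widehat\Omega^{-1}(\mathbb E_ng_h).$$
In Example 2 we take $\widehat\Omega=\tau(1-\tau)\mathbb E_n[bb']$. Then $Q$ is exactly the optimally weighted criterion of Kankanala (2025).

### 2.2 Gaussian process priors

Fix $\alpha>t$. Let $\Gamma$ be a centered Gaussian measure on $\mathbf H^t$ whose reproducing kernel Hilbert space $\mathbb H$ has norm equivalent to $\|\cdot\|_{\alpha+d/2}$. The Matérn process of regularity $\alpha$ is an example. We use the conditioned prior $\Gamma(\cdot\mid\mathcal H)$.

Kankanala (2025) instead divides the process by $\sqrt K$. That would multiply the bound on the standardized bias in Theorem 2 by $\sqrt K$. Conditioning controls the nonlinearity without this cost.

## 3 Theory

### 3.1 Assumptions on the Generalized Residual

Without loss of generality, $\mathbb E[bb']=I$.

**Condition 1** (Residual, instruments and weights).

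1. $\sup_w|b(w)|^2\le CK$.
2. The eigenvalues of $\mathbb E[\rho_0\rho_0'\mid W]$ lie in $[1/C,C]$, and $\mathbb E[|\rho_0|^4\mid W]\le C$.
3. For some $\kappa\in[1/2,1]$ and all $h\in\mathcal H$, $|\rho_h-\rho_0|\le C$ and $\mathbb E[|\rho_h-\rho_0|^2\mid W]\le C\|h-h_0\|^{2\kappa}$.
4. $D$ is a linear operator with $\|Dv\|_P\le C\|v\|$. It plays the role of the derivative of $m$ at $h_0$.
5. $\|\Omega^{1/2}\widehat\Omega^{-1}\Omega^{1/2}-I\|_{op}=O_P(w_n)$.

**Condition 2** (Quadratic remainder). For all $h\in\mathcal H$, $\|m(\cdot,h)-D(h-h_0)\|_P\le C\|h-h_0\|^2$.

In Example 2, suppose the conditional density $f(y\mid x,w)$ is bounded and Lipschitz in $y$. Then parts 2–4 of Condition 1 and Condition 2 hold in the sup norm, with $\kappa=1/2$ and $Dv=\mathbb E[f(h_0(X)\mid X,W)v(X)\mid W]$. This places no restriction on the dependence between $X$ and $W$. The same conditions hold in $L^2$ if $X$ has a bounded density given $W$. When $K^2/n\to0$, Chebyshev's inequality gives $w_n=K/\sqrt n$.

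In Example 1, $\kappa=1$ and the remainder is zero. The two-step weight $\mathbb E_n[g_{\tilde h}g_{\tilde h}']$ adds to $w_n$ the sup-norm error of the preliminary estimator $\tilde h$.

Define the standardized population moments and their linearization:
$$M(h)=\sqrt n\,\Omega^{-1/2}\mathbb Eg_h,\qquad Av=\sqrt n\,\Omega^{-1/2}\mathbb E[Dv\otimes b].$$
Fix a sequence $L_n$ with $L_n/(K\log n)\to\infty$. The functions that the moments cannot clearly distinguish from $h_0$ form the set
$$\mathcal N_n=\{h\in\mathcal H:\ |M(h)|^2\le L_n\ \text{ or }\ |A(h-h_0)|^2\le L_n\}.$$
Its size and nonlinearity are
$$\omega_n=\sup_{\mathcal N_n}\|h-h_0\|,\qquad \lambda_n=\sup_{\mathcal N_n}|M(h)-A(h-h_0)|.$$
All approximation errors below are governed by
$$\Delta_n=L_n\omega_n^\kappa+\sqrt{L_n}\,\lambda_n+L_n^2/\sqrt n+L_nw_n.$$
The next condition is one way to ensure $\Delta_n\to0$.

**Condition 3** (Mild ill-posedness). For some $\zeta\ge0$:

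1. For each $\varepsilon>0$, $\liminf_n\inf\{\|\Pi_Km(\cdot,h)\|_P:h\in\mathcal H,\ \|h-h_0\|\ge\varepsilon\}>0$.
2. $\|v\|_{-\zeta}\le C\|Dv\|_P$.
3. $\|(I-\Pi_K)Dv\|_P\le CK^{-(s+\zeta)/d}\|v\|_s$ for $s\in\{t,\alpha+d/2\}$.

For a fixed law, part 1 follows by compactness if $m$ is continuous, $h_0$ is its only zero in $\mathcal H$, and $\Pi_K\to I$ strongly. Parts 2 and 3 are the usual link and first-stage conditions.

**Proposition 1** (Sufficient smoothness). *Suppose Conditions 1–3 hold, $L_n\asymp K\log^2n$, and $L_nw_n$ decays polynomially. Suppose also that either*

*(a) $K\asymp n^{d/(2\alpha+d)}$ and $\alpha>\zeta+2d+2e$, or*

*(b) $K\asymp n^{d/(2\alpha+2\zeta+d)}$ and $\alpha>\max\{d/\kappa+e,\ \zeta+d+2e,\ 3d/2-\zeta\}$.*

*If $t$ is close enough to $\alpha$, then $\Delta_n+\sqrt{nL_n}\,\omega_n^2=O(n^{-c})$ for some $c>0$. In case (a), the same $K$ and $t$ serve every smaller $\zeta$.*

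We call these hypotheses the *mildly ill-posed setting*. With $e=0$, case (b) asks for the smoothness that Kankanala (2025, Condition 4.11) already needs for regular functionals under a quadratic remainder bound. No local curvature condition is assumed. It is obtained by interpolation, in the spirit of Chen, Chernozhukov, Lee and Newey (2014).

### 3.2 Gaussian Approximation

Consider the experiment in which $A$ is known and one observes
$$y=Ah_0-Z,\qquad Z\sim N(0,I_K).$$
Its exact posterior is $d\mu_y(h)\propto e^{-|y-Ah|^2/2}d\mu(h)$.

**Theorem 1** (Approximation for a general prior). *Suppose Condition 1 holds, $\Delta_n\to0$, and*
$$\mu\{h:|A(h-h_0)|\le1\}\ge e^{-o(L_n)}. \tag{2}$$
*Then $Z$ can be constructed on an enlargement of the sample space so that*
$$\|\mu_n-\mu_y\|_{TV}=O_P(\Delta_n).$$

The prior may be hierarchical, shape-restricted or otherwise non-Gaussian. The proof uses no entropy bound. Condition (2) is automatic for most truths drawn from the prior, which leads to the following result.

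**Corollary 1** (Calibration for every prior). *Let $\rho_h$ be a function of $Y-h(X)$, and let $Y=h_0(X)+U$. Let $h_0\sim\mu$ be independent of the sample of $(U,X,W)$, where $\mu$ is any prior on $\mathcal H$. Suppose that Condition 1 and $\Delta_n\to0$ hold uniformly over $h_0\in\mathcal H$, with a common $D$. Then, for every real functional $\phi$ whose prior law has no atoms,*
$$\mu_n\{h:\phi(h)\le\phi(h_0)\}\rightsquigarrow\mathrm{Uniform}[0,1].$$

Equal-tailed credible intervals for $\phi(h_0)$ thus have asymptotically exact coverage on average over the prior, whether or not $\phi$ is linear or smooth.

### 3.3 Inference

We now hold the truth fixed.

**Condition 4** (Gaussian prior). The prior is $\mu=\Gamma(\cdot\mid\mathcal H)$. The truth lies in a compact subset $\mathcal H_0$ of $\mathbb H$ on which $\|h\|_t\le R/2$.

Let $A^*$ be the adjoint of $A:\mathbb H\to\mathbb R^K$, and put $V=(I+A^*A)^{-1}$. Identify each continuous linear functional $\ell$ on $\mathbf H^t$ with its representer in $\mathbb H$. In the Gaussian experiment, the posterior for the unconditioned prior $\Gamma$ is
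$$\Gamma_y=N(h_y,V),\qquad h_y=h_0-Vh_0-VA^*Z.$$
The variance of $\ell(h)$ under $\Gamma_y$ is $s(\ell)^2=\langle\ell,V\ell\rangle_{\mathbb H}$. Let $\hat h$ be the quasi-posterior mean, and let $\hat s(\ell)$ be the quasi-posterior standard deviation of $\ell(h)$.

**Theorem 2** (Bernstein–von Mises). *Suppose Conditions 1 and 4 hold and $\Delta_n\to0$. Then*
$$\|\mu_n-\Gamma_y\|_{TV}+\sup_{\ell\ne0}\frac{|\ell(\hat h-h_y)|}{s(\ell)}+\sup_{\ell\ne0}\Big|\frac{\hat s(\ell)}{s(\ell)}-1\Big|=O_P(\Delta_n).$$
*The standardized bias $\beta_n=\sup_{\ell\neq0}|\ell(Vh_0)|/s(\ell)$ tends to zero. If $\mathcal H_0$ is only bounded in $\mathbb H$, the display still holds and $\beta_n\le\|h_0\|_{\mathbb H}$.*

A deterministic family $\mathcal L_n$ of functionals has *polynomial size* if it has at most $n^C$ members or consists of point evaluations. Its simultaneous credible set is
$$C_n=\{h:|\ell(h-\hat h)|\le\hat c\,\hat s(\ell)\text{ for all }\ell\in\mathcal L_n\},$$
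where $\hat c$ is the $(1-\gamma)$-quantile of $\sup_{\mathcal L_n}|\ell(h-\hat h)|/\hat s(\ell)$ under $\mu_n$. The family of all point evaluations gives a uniform credible band.

**Theorem 3** (Frequentist coverage). *Suppose Conditions 1 and 4 hold and $\Delta_n\to0$.*

*(i) If $\mathcal L_n$ has polynomial size and $\Delta_n\log n\to0$, then $\liminf P(h_0\in C_n)\ge1-\gamma$.*

*(ii) Let $N_n$ be any deterministic continuous seminorms on $\mathbf H^t$, and let $\hat c$ be the $(1-\gamma)$-quantile of $N_n(h-\hat h)$ under $\mu_n$. For every $\varepsilon>0$,*
$$\liminf P\{N_n(h_0-\hat h)\le(1+\varepsilon)\hat c\}\ge1-\gamma.$$

For a single functional the limiting coverage can be computed. Let $\pi_n=\|V\ell\|_{\mathbb H}^2/s(\ell)^2\in[0,1]$, the share of posterior variance due to the prior. Let $z=\Phi^{-1}(1-\gamma/2)$. In the spirit of Efron (2015), define
$$\hat v(\ell)^2=n\,\hat k'\widehat\Omega^{-1}\hat k,\qquad\hat k=\mathrm{Cov}_{\mu_n}\big(\mathbb E_ng_h,\ \ell(h)\big).$$
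This quantity requires only the posterior draws. No derivative or conditional density is estimated.

**Corollary 2** (Regular and irregular functionals). *Suppose Conditions 1 and 4 hold and $\Delta_n\to0$.*

*(i) For any sequence $\ell=\ell_n\neq0$, the interval $\ell(\hat h)\pm z\hat s(\ell)$ has coverage $2\Phi(z/\sqrt{1-\pi_n})-1+o(1)$. If $\limsup\pi_n<1$, the coverage of $\ell(\hat h)\pm z\hat v(\ell)$ tends to $1-\gamma$.*

*(ii) Let $P$ and $\ell$ be fixed. Suppose $\Pi_K\to I$ strongly and $\sqrt n\|(I-\Pi_K)Dv\|_P\le C\|v\|_{\mathbb H}$. With $\Sigma_0=\mathbb E[\rho_0\rho_0'\mid W]^{-1}$, suppose that*
$$\sigma_\ell^2=\sup_v\frac{\ell(v)^2}{\mathbb E[(Dv)'\Sigma_0Dv]}\in(0,\infty).$$
*Then $\pi_n\to0$, $n\hat s(\ell)^2\to\sigma_\ell^2$ in probability, and $\sqrt n\,\ell(\hat h-h_0)\rightsquigarrow N(0,\sigma_\ell^2)$.*

*(iii) In case (a) of the mildly ill-posed setting, suppose $\zeta>0$ and $\|Dv\|_P\le C\|v\|_{-\zeta}$. For $\ell(h)=h(x)$, we have $s(\ell)\asymp n^{-\alpha/(2\alpha+2\zeta+d)}$ and $\limsup\pi_n<1$.*

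The quantity $\sigma_\ell^2$ is the usual semiparametric variance bound (Ai and Chen, 2012; Severini and Tripathi, 2012). Part (ii) needs only its finiteness, whereas Kankanala (2025, Theorem 4) requires the representer to lie in $D^*D\,\mathbb H$. Parts (i) and (iii) give asymptotically exact intervals for $h_0(x)$.

### 3.4 Adaptation

The prior is fixed, but the truth may be much smoother than the prior. Let
$$\mathcal C^p(B)=\{h:|h_{jk}|\le B2^{-j(p+d/2)}\},\qquad \epsilon_n(p,\zeta)=(\log n/n)^{p/(2p+2\zeta+d)}.$$
Set $\bar j=\lfloor d^{-1}\log_2n\rfloor$. Let $\hat s_{jk}$ be the quasi-posterior standard deviation of $h_{jk}$. The estimator is
$$\hat h^{\,T}=\sum_{j\le\bar j}\sum_k\hat h_{jk}\,\mathbb 1\{|\hat h_{jk}|>4\sqrt{\log n}\;\hat s_{jk}\}\,\psi_{jk}.$$

Honest adaptive bands require a restriction such as self-similarity (Low, 1997). For given $\Lambda,j_0,j_1$, we use
$$\|h_0-P_jh_0\|_\infty\le\Lambda\|P_{j+j_1}h_0-P_jh_0\|_\infty\qquad\text{for all }j\ge j_0. \tag{3}$$
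If $\|h_0-P_jh_0\|_\infty\asymp2^{-jp}$, as in Giné and Nickl (2010), then (3) holds with $\Lambda=2$ and $j_1$ large.

Let $\hat c$ be the critical value of $C_n$ for the family of coefficients with $j\le\bar j$. Put
$$u_j(x)=\hat c\sum_{l\le j}\sum_k\hat s_{lk}|\psi_{lk}(x)|,\qquad H_j(x)=u_j(x)+\Lambda\big(\|(P_{j+j_1}-P_j)\hat h\|_\infty+\|u_{j+j_1}\|_\infty\big).$$
Let $\hat j$ minimize $\|H_j\|_\infty$ over $j_0\le j\le\bar j-j_1$. The band is $P_{\hat j}\hat h(x)\pm H_{\hat j}(x)$.

**Theorem 4** (Adaptive estimation and bands). *In the mildly ill-posed setting, suppose Condition 4 holds and $h_0\in\mathcal C^p(B)$ for some $p>\alpha+d/2$. Then:*

*(i) $\|\hat h^{\,T}-h_0\|_\infty=O_P(\epsilon_n(p,\zeta))$.*

*(ii) $\|H_{\hat j}\|_\infty=O_P(\epsilon_n(p,\zeta))$.*

*(iii) Under (3), the band contains the graph of $h_0$ with probability at least $1-\gamma-o(1)$.*

With $K$ as in case (a), neither procedure uses $p$, $B$ or $\zeta$. The link condition is needed only in $L^2$. No sup-norm stability of the inverse operator is assumed.

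### 3.5 Weak Identification and Optimality

A researcher does not know whether $\Delta_n$ is small, but the data can check it. Define
$$\widehat\Theta=\{h\in\mathcal H:Q(h)\le5L_n\},\qquad r_n=(\log n)^{-2/\kappa}\min\{L_n^{-1/\kappa},(nL_n)^{-1/4}\}.$$
Report $C_n^*=\widehat\Theta\cap C_n$ if the $\|\cdot\|$-diameter of $\widehat\Theta$ is at most $r_n$. Otherwise report $C_n^*=\widehat\Theta$. Write
$$\nu(h)=\sqrt n\,\Omega^{-1/2}(\mathbb E_n-\mathbb E)(g_h-g_{h_0}).$$

**Theorem 5** (Validity without identification). *Let $\mathcal P$ be a class of pairs $(P,h_0)$ that satisfy (1) and Conditions 1, 2 and 4, with common constants and $w_n=K/\sqrt n$. Let $\mathcal L_n$ have polynomial size, and suppose $L_n^2\log n/\sqrt n\to0$. Then*

*(i) $\liminf_n\inf_{\mathcal P}P(h_0\in C_n^*)\ge1-\gamma$.*

*Suppose in addition that $\sup_{\mathcal H}|\nu(h)|=O_P(\sqrt K)$. Then, with probability tending to one:*

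*(ii) In the mildly ill-posed setting, $C_n^*=\widehat\Theta\cap C_n$.*

*(iii) In every setting, each $h\in C_n^*$ satisfies*
$$\|m(\cdot,h)\|_P\le\bar\epsilon_n:=C\sqrt{L_n/n}+\sup_{h'\in\mathcal H}\|(I-\Pi_K)m(\cdot,h')\|_P.$$

The bound on $\nu$ is a standard bracketing bound. It holds in both examples when $t>d/(2\kappa)$ (Kankanala, 2025, Lemma 3).

In Example 2, $\mathcal P$ may contain every law with a bounded Lipschitz conditional density and a solution in $\mathcal H_0$, subject only to Condition 1.1. The instruments may be weak, discrete or irrelevant.

**Theorem 6** (Lower bounds for quantile IV). *Consider Example 2.*

*(i) Fix a law $P$ whose conditional density has supremum and Lipschitz constant strictly below $C_0$. Suppose $\|h_n-h_0\|_\infty\to0$ and $\|m(\cdot,h_n)\|_P\le c_0/\sqrt n$. Then, for large $n$, there are laws $P_n$ with solution $h_n$, the same distribution of $W$, and density constants at most $C_0$, with the following property. Any interval with asymptotic coverage $1-\gamma$ under both $P$ and $P_n$ has length at least $|\ell(h_n-h_0)|$, with $P$-probability at least $1-2\gamma-Cc_0-o(1)$.*

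*In the mildly ill-posed setting with Condition 4, one can take $\|h_n-h_0\|_{\mathbb H}\le c$ and $\ell(h_n-h_0)=c\,s(\ell)$, with $c$ and $c_0$ as small as desired.*

*(ii) Fix a law of $(X,W)$ that satisfies Condition 1.1. Suppose $Tv=\mathbb E[v(X)\mid W]$ satisfies parts 2 and 3 of Condition 3, and $\|Tv\|_P\le C\|v\|_{-\zeta}$. Among the laws in Theorem 4 with this marginal, no estimator has sup-norm error $o_P(\epsilon_n(p,\zeta))$ uniformly.*

**Remark 1** (Optimal length). By Theorem 2, $\ell(\hat h)\pm(z+B)\hat s(\ell)$ is valid whenever $\|h_0\|_{\mathbb H}\le B$. By Theorem 6(i), no interval that is honest over this ball is shorter by more than a constant factor. The comparison holds separately for each functional and each law in the mildly ill-posed setting.

**Remark 2** (Severely ill-posed models). Fix a point-identified law in Example 2, and let
$$\vartheta(\epsilon)=\sup\{|\ell(h-h_0)|:h\in\mathcal H_0,\ \|m(\cdot,h)\|_P\le\epsilon\}.$$
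By Theorem 5(iii), $\ell(C_n^*\cap\mathcal H_0)$ has diameter at most $2\vartheta(\bar\epsilon_n)$. By Theorem 6(i) and compactness, an interval that is honest over $\mathcal H_0$ needs length of order $\vartheta(c_0/\sqrt n)$. In severely ill-posed models $\vartheta(\epsilon)\asymp|\log\epsilon|^{-r}$, and the two orders agree whenever $\bar\epsilon_n$ decays polynomially.

## 4 Conclusion

The quasi-posterior of a nonparametric structural function behaves like an exact posterior in a Gaussian inverse problem. One set of posterior draws therefore supports inference on averages, point values and the whole function.

### 4.1 Remarks

The smoothness thresholds in Proposition 1 are sufficient, and we do not claim that they are necessary. For severely ill-posed nonlinear models, our general guarantee concerns $C_n^*$ and not the credible set alone. Computing the diameter of $\widehat\Theta$ is a nonconvex problem, and we give no complexity bound for it.

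### 4.2 Extensions

Theorem 1 reduces questions about other priors to the Gaussian experiment. Coverage of hierarchical priors at a fixed truth, for a non-diagonal operator, is a natural next problem.

## Appendix: Proofs

Write $\delta=h-h_0$ and $L=L_n$. Under Condition 1 the eigenvalues of $\Omega$ are bounded above and away from zero, so
$$|M(h)|\asymp\sqrt n\,\|\Pi_Km(\cdot,h)\|_P,\qquad|Av|\asymp\sqrt n\,\|\Pi_KDv\|_P. \tag{4}$$
Put $S(h)=\sqrt n\,\Omega^{-1/2}\mathbb E_ng_h$ and $\xi=S(h_0)$. Then $S=\xi+M+\nu$, and $Q=|S|^2(1+O_P(w_n))$ uniformly in $h$.

We use two published bounds.

**(F1)** (Bonis, 2020, Theorem 1.) Let $X_i\in\mathbb R^K$ be i.i.d. with mean zero, identity covariance and finite fourth moments. The 2-Wasserstein distance between $n^{-1/2}\sum X_i$ and $N(0,I_K)$ is at most $14K^{1/4}\|\mathbb E[X_1X_1'|X_1|^2]\|_{HS}^{1/2}/\sqrt n$.

**(F2)** (Chernozhukov, Chetverikov and Kato, 2014, Corollary 2.1.) Let $F$ be the supremum of the absolute value of a separable centered Gaussian process with unit variances. Then $\sup_xP(|F-x|\le\varepsilon)\le4\varepsilon(\mathbb EF+1)$.

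The inequalities of Talagrand, Anderson, Khatri–Šidák, Dudley and Fano, and the Cameron–Martin theorem, are used in their textbook forms (Giné and Nickl, 2016).

**Lemma 1.** *Under the hypotheses of Theorem 1, there are $Z\sim N(0,I_K)$ and a random set $\mathcal G\subset\mathcal H$ such that:*

*(a) $\sup_{\mathcal G}|\mathcal R(h)|=O_P(\Delta_n/\sqrt L)$, where $\mathcal R(h)=S(h)-Z-A\delta$;*

*(b) $\sup_{\mathcal G}|\log(d\mu_n/d\mu_y)|=O_P(\Delta_n)$;*

*(c) $\mu_n(\mathcal G^c)+\mu_y(\mathcal G^c)\le e^{-cL}$ with probability tending to one;*

*(d) $d\mu_n/d\mu\le e^{o_P(L)}$ everywhere.*

*Proof.* **Coupling.** For $X_1=\Omega^{-1/2}g_{h_0}$, Condition 1 gives $\mathbb E[X_1X_1'|X_1|^2]\preceq CK\,I$. By (F1), we can draw $Z$ from $\xi$ and independent randomness so that $\mathbb E|\xi-Z|^2\le CK^2/n$. Both $|\xi|$ and $|Z|$ are $O_P(\sqrt K)=o_P(\sqrt L)$.

**Discarding a set of small prior mass.** Fix $h$ and put $\eta_h=\min(1,\|\delta\|^\kappa)$. The vector $\Omega^{-1/2}(g_h-g_{h_0})$ has norm at most $C\sqrt K$. Its second moment in each unit direction is at most $C\eta_h^2$, so $\mathbb E|\nu(h)|\le C\eta_h\sqrt K$. Talagrand's inequality over the unit sphere gives, with probability at least $1-e^{-x}$,
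$$|\nu(h)|\le C_1\big(\eta_h\sqrt{K+x}+x\sqrt{K/n}\big). \tag{5}$$
Take $x=c_1L$. Since $K=o(L)$ and $L^2/\sqrt n\to0$, a small $c_1$ makes the right side at most $\sqrt L/4$ for large $n$.

Let $\mathcal B$ be the random set of $h$ for which (5) fails. By Fubini's theorem, $\mathbb E\mu(\mathcal B)\le e^{-c_1L}$. Hence $\mu(\mathcal B)\le e^{-c_1L/2}$ with probability tending to one. Set $\mathcal G=\mathcal N_n\setminus\mathcal B$.

**Comparison on $\mathcal G$.** We have $\mathcal R=(\xi-Z)+(M-A\delta)+\nu$. On $\mathcal G$, therefore,
$$|\mathcal R|\le O_P(K/\sqrt n)+\lambda_n+C\big(\omega_n^\kappa\sqrt L+L^{3/2}/\sqrt n\big),$$
which proves (a). Also $|Z+A\delta|\le|Z|+\sqrt L+\lambda_n=O_P(\sqrt L)$ on $\mathcal G$. It follows that
$$\sup_{\mathcal G}\big|Q(h)-|Z+A\delta|^2\big|=O_P(\Delta_n). \tag{6}$$

**The complement of $\mathcal G$.** Outside $\mathcal N_n\cup\mathcal B$, both $|M(h)|$ and $|A\delta|$ exceed $\sqrt L$, while $|\nu(h)|\le\sqrt L/4$. With probability tending to one, $Q(h)$ and $|Z+A\delta|^2$ are then at least $L/5$ throughout this region. Both likelihoods are at most one on $\mathcal B$. So each has $\mu$-integral over $\mathcal G^c$ at most $e^{-L/10}+e^{-c_1L/2}$.

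**Normalizing constants.** Note that $|y-Ah|=|Z+A\delta|$. By (2), the Gaussian likelihood has $\mu$-integral at least
$$e^{-o(L)}e^{-(|Z|+1)^2/2}=e^{-o_P(L)}.$$
Its integral over $\mathcal G^c$ is thus a fraction at most $e^{-cL}$ of the total. By (6), the two integrals over $\mathcal G$ agree up to a factor $e^{O_P(\Delta_n)}$. Since $e^{-cL}=o(n^{-1/2})=o(\Delta_n)$, parts (b)–(d) follow. ∎

**Proof of Theorem 1.** Combine parts (b) and (c) of Lemma 1. ∎

**Proof of Corollary 1.** The set $A(\mathcal H)$ lies in a ball of radius $C\sqrt n$ in $\mathbb R^K$. Partition this ball into $e^{O(K\log n)}$ cells of diameter at most one. Put $L'=(LK\log n)^{1/2}$, so that $K\log n\ll L'\ll L$.

The cells whose preimages have prior mass below $e^{-L'}$ have total mass $o(1)$. Hence (2) holds uniformly over a set of truths with prior probability tending to one, and Theorem 1 applies uniformly on that set.

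The vector $\xi$ depends only on the sample of $(U,W)$, so $Z$ is independent of $h_0$. Thus $\mu_y$ is the conditional law of $h_0$ given $y$. Under this law $\phi$ has no atoms, so $\mu_y\{\phi(h)\le\phi(h_0)\}$ is exactly uniform. It differs from the quasi-posterior rank by at most $\|\mu_n-\mu_y\|_{TV}$. ∎

**Proof of Proposition 1.** Put $\theta=(t-e)/(t+\zeta)$. Splitting the wavelet expansion at level $j$ gives
$$\|\delta\|\lesssim2^{j(\zeta+e)}\|\delta\|_{-\zeta}+2^{-j(t-e)}R.$$
Optimizing over $j$ yields $\|\delta\|\lesssim\|\delta\|_{-\zeta}^\theta$ on $\mathcal H$.

Let $\varepsilon_n=\sqrt{L/n}+K^{-(t+\zeta)/d}$. If $|A\delta|^2\le L$, then (4) and Condition 3 give $\|\delta\|^{1/\theta}\lesssim\varepsilon_n$. If $|M(h)|^2\le L$, then Conditions 2 and 3 give $\|\delta\|^{1/\theta}\lesssim\varepsilon_n+\|\delta\|^2$. In the latter case $\|\delta\|\to0$ uniformly, by Condition 3.1. Provided $\theta>1/2$, the quadratic term can be absorbed, and so
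$$\omega_n\lesssim\varepsilon_n^\theta,\qquad\lambda_n\lesssim\sqrt n\,\omega_n^2.$$

Write $K\asymp n^k$. In both cases $K\gtrsim n^{d/(2\alpha+2\zeta+d)}$, so $\varepsilon_n\lesssim n^{-(1-k)/2}K^{(\alpha-t)/d}\log n$. By continuity in $t$, it suffices to check at $t=\alpha$ that
$$\kappa\theta(1-k)>2k,\qquad2\theta(1-k)>1+k,\qquad k<1/4.$$
The second inequality also gives $\theta>1/2$.

In case (b), these are the three stated inequalities. In case (a), they read
$$\kappa\alpha(\alpha-e)>d(\alpha+\zeta),\qquad2\alpha(\alpha-e)>(\alpha+d)(\alpha+\zeta),\qquad\alpha>3d/2.$$
All three follow from $\alpha^2>\alpha\zeta+2\alpha d+2\alpha e$, together with $\alpha>\max(\zeta,2d)$ and $\kappa\ge1/2$. Decreasing $\zeta$ only increases $\theta$. ∎

**Proof of Theorem 2.** The Cameron–Martin unit ball of $N(0,V)$ is
$$\mathcal E=\{v:\|v\|_{\mathbb H}^2+|Av|^2\le1\},$$
and $s(\ell)=\sup_{\mathcal E}\ell(v)$. For a small constant $c$, we have $h_0+c\mathcal E\subset\mathcal N_n$. Hence
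$$\sup_{\mathcal E}\|v\|\le C\omega_n\to0. \tag{7}$$

**Prior mass.** Let $\mathcal K=\{v:\|v\|_t\le R/2,\ \max_i|(Av)_i|\le K^{-1/2}\}$. Each coordinate of $Av$ has variance at most $Cn$ under $\Gamma$. The Cameron–Martin theorem and the Khatri–Šidák inequality give
$$\Gamma(h_0+\mathcal K)\ge e^{-\|h_0\|_{\mathbb H}^2/2}\,\Gamma(\|v\|_t\le R/2)\,(c/\sqrt{nK})^K\ge e^{-CK\log n}.$$
So (2) holds and Lemma 1 applies, with $\mu_y=\Gamma_y(\cdot\mid\mathcal H)$.

**Bias.** We have $\beta_n=\|V^{1/2}h_0\|_{\mathbb H}=\sup_{v\in\mathcal E}\langle v,h_0\rangle_{\mathbb H}\le\|h_0\|_{\mathbb H}$. By (7), any sequence $v_n$ chosen from the sets $\mathcal E$ converges weakly to zero in $\mathbb H$. Therefore $\beta_n\to0$ uniformly over a compact $\mathcal H_0$.

**Removing the conditioning.** By (7), each coefficient has standard deviation $s_{jk}\lesssim\min(\omega_n,2^{-j(\alpha+d/2)})$ under $\Gamma_y$. Draw $Z$ and then $h\sim\Gamma_y$. Then $\delta$ is Gaussian, with mean in $\beta_n\mathcal E$ and covariance $V+VA^*AV\preceq2V$. Since $t<\alpha$,
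$$\mathbb E\|\delta\|_t^2\lesssim\sum_j2^{j(2t+d)}\min\big(\omega_n^2,2^{-j(2\alpha+d)}\big)\lesssim\omega_n^c.$$
All moments of a Gaussian norm are comparable. Markov's inequality with a high moment therefore gives $\Gamma_y(\mathcal H^c)=O_P(\omega_n^2)=O_P(\Delta_n^2)$. Consequently
$$\Gamma_y(\mathcal G^c)=O_P(\Delta_n^2),\qquad d\mu_n/d\Gamma_y=1+O_P(\Delta_n)\ \text{ uniformly on }\mathcal G.$$
This proves the total variation bound.

**Moments.** For any function $F$, Lemma 1(c)–(d) and the Cauchy–Schwarz inequality give
$$|\mu_nF-\Gamma_yF|\le O_P(\Delta_n)(\Gamma_yF^2)^{1/2}+e^{o_P(L)-cL/2}(\mu F^2)^{1/2}.$$
The random factors do not depend on $F$. Take $F=\{\ell(h-h_y)/s(\ell)\}^i$ for $i=1,2$. Then $\Gamma_yF^2\le3$.

We have $s(\ell)\ge c\|\ell\|_{\mathbb H}/\sqrt n$ and $\|h_y\|_{\mathbb H}\le\|h_0\|_{\mathbb H}+|Z|$. Hence $\mu F^2\le Cn^2(1+|Z|)^4$, uniformly in $\ell$. The second term is negligible because $L/\log n\to\infty$. This gives the two remaining bounds. ∎

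**Lemma 2.** *Let $G\sim N(0,V)$. For every closed symmetric convex set $\mathcal K$,*
$$P(h_y-h_0\in\mathcal K)\ge P(G\in\mathcal K)-\beta_n.$$

*Proof.* Put $u=Vh_0$ and $\mathcal K'=(\mathcal K+u)\cap(\mathcal K-u)$, which is symmetric and convex. The vector $-VA^*Z$ has covariance $V-V^2\preceq V$. By Anderson's inequality,
$$P(h_y-h_0\in\mathcal K)\ge P(-VA^*Z\in\mathcal K')\ge P(G\in\mathcal K').$$
The Cameron–Martin norm of $u$ for $N(0,V)$ is $\beta_n$. If $\beta_n>0$, write $G=(u/\beta_n)G_1+G_2$, with $G_1$ standard normal and independent of $G_2$.

Given $G_2$, the event $G\in\mathcal K$ restricts $G_1$ to an interval. Replacing $\mathcal K$ by $\mathcal K'$ shortens that interval by $\beta_n$ at each end. The loss of probability is at most $2\beta_n/\sqrt{2\pi}\le\beta_n$. ∎

**Proof of Theorem 3.** Choose $\eta_n\to0$ with $\Delta_n=o(\eta_n)$. In part (i), also require $\eta_n\log n\to0$.

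In part (i), let $N(v)=\sup_{\mathcal L_n}|\ell(v)|/s(\ell)$, and let $\widehat N$ be its version with $\hat s$. In part (ii), let $N=\widehat N=N_n$. Let $c_n$ be the $(1-\gamma-\eta_n)$-quantile of $N(G)$, and put $\sigma=\sup_{\mathcal E}N$. Since $N$ is a supremum of linear functionals, $N(G)$ stochastically dominates $\sigma|N(0,1)|$. Thus $\sigma\le Cc_n$.

By Theorem 2, with probability tending to one,
$$|\widehat N-N|\le\eta_nN,\qquad N(\hat h-h_y)\le\eta_n\sigma,\qquad\|\mu_n-\Gamma_y\|_{TV}\le\eta_n.$$
On this event,
$$\hat c\ge(1-C\eta_n)c_n,\qquad\widehat N(\hat h-h_0)\le(1+\eta_n)N(h_y-h_0)+C\eta_nc_n. \tag{8}$$
Lemma 2 gives $P\{N(h_y-h_0)\le c_n\}\ge1-\gamma-\eta_n-\beta_n$. Together with (8), this proves part (ii).

For part (i), we first show that $\mathbb EN(G)\lesssim\sqrt{\log n}$. For at most $n^C$ functionals this is the Gaussian maximal inequality. For point evaluations $\ell_x$, the constant function $c/\sqrt n$ lies in $\mathcal E$, so $s(\ell_x)\ge c/\sqrt n$. Sobolev embedding gives $s(\ell_x-\ell_{x'})\lesssim|x-x'|^a$ for some $a>0$. The studentized process therefore has covering numbers at most $(Cn/\varepsilon)^C$, and Dudley's inequality gives the claim. Markov's inequality then gives $c_n\lesssim\sqrt{\log n}$.

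By (8), $h_0$ is covered when $N(h_y-h_0)\le(1-C'\eta_n)c_n$. By Lemma 2 and (F2), this event has probability at least $1-\gamma-\beta_n-O(\eta_n\log n)$. ∎

**Proof of Corollary 2.** (i) Write $s=s(\ell)$. We have $s^2=\|V\ell\|_{\mathbb H}^2+|AV\ell|^2$. By Theorem 2,
$$\ell(\hat h-h_0)/s=-Z'AV\ell/s+o_P(1).$$
The leading term is $N(0,1-\pi_n)$, which gives the first claim.

For the second claim, write $S(h)=Z+A\delta+\mathcal R(h)$. On $\mathcal H$, $|\mathcal R|\le|\xi-Z|+C\sqrt{nK}$. So Lemma 1(a) and (c) give $\mu_n|\mathcal R|^2=o_P(1)$.

For a unit vector $u$, the functional $u'A$ has $s(u'A)\le1$. Polarizing the variance bound in Theorem 2 gives
$$\mathrm{Cov}_{\mu_n}(u'Ah,\ell(h))=u'AV\ell+o_P(s),$$
uniformly in $u$. Hence $|\mathrm{Cov}_{\mu_n}(S(h),\ell(h))-AV\ell|=o_P(s)$. It follows that $\hat v(\ell)/s=\sqrt{1-\pi_n}+o_P(1)$, which proves the claim.

(ii) By the Riesz theorem, there is a function $q$ with $\ell(v)=\mathbb E[q'Dv]$ and $\mathbb E[q'\Sigma_0^{-1}q]=\sigma_\ell^2$. We use the identity
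$$s^2=\min_{u\in\mathbb R^K}\{|u|^2+\|\ell-A^*u\|_{\mathbb H}^2\},$$
whose minimizer is $u_n=AV\ell$.

Choose $u$ to represent the instrument $\Pi_Kq$, so that $u'Av=\mathbb E[(\Pi_Kq)'Dv]$ and $n|u|^2=\mathbb E[(\Pi_Kq)'\Sigma_0^{-1}\Pi_Kq]\to\sigma_\ell^2$. Then
$$\ell(v)-u'Av=\mathbb E\big[\{(I-\Pi_K)q\}'(I-\Pi_K)Dv\big]=o(n^{-1/2})\|v\|_{\mathbb H}.$$
Thus $\limsup ns^2\le\sigma_\ell^2$.

Conversely, fix $v\in\mathbb H$. Then $u_n'Av=\ell(v)-\langle V\ell,v\rangle_{\mathbb H}\to\ell(v)$, because $\|V\ell\|_{\mathbb H}\le s\to0$. By Cauchy–Schwarz, $|Av|^2\le n\mathbb E[(Dv)'\Sigma_0Dv]$. Since $\mathbb H$ is dense, $\liminf n|u_n|^2\ge\sigma_\ell^2$.

Finally, $|u_n|^2=(1-\pi_n)s^2$. So $\pi_n\to0$ and $ns^2\to\sigma_\ell^2$, and the normal limit follows from (i).

(iii) Define the convex function
$$F(a)=\langle\ell,(I+aA^*A)^{-1}\ell\rangle_{\mathbb H}=\sup\{v(x)^2:\|v\|_{\mathbb H}^2+a|Av|^2\le1\}.$$
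It satisfies $F(1)=s^2$ and $-F'(1)=(1-\pi_n)s^2$.

The constraint implies $\|v\|_{-\zeta}\lesssim(an)^{-1/2}+o(n^{-1/2})$, by Condition 3 and $\zeta>0$. Summing over wavelet levels gives $F(a)\le C(an)^{-2\alpha/(2\alpha+2\zeta+d)}$ for each fixed $a\ge1$ and large $n$. The constant $C$ does not depend on $a$.

For a lower bound, choose $j$ with $2^{j(2\alpha+2\zeta+d)}\asymp n$. Put $v=\sum_{j<l\le j+l_0}\sum_k\psi_{lk}(x)\psi_{lk}$. The kernel of $P_j$ has diagonal of order $2^{jd}$. So $v(x)=\|v\|_0^2\asymp2^{jd}$ for a large constant $l_0$. Also $\|v\|_{\mathbb H}^2+|Av|^2\lesssim2^{j(2\alpha+2d)}$. Hence $F(1)\gtrsim2^{-2j\alpha}\asymp n^{-2\alpha/(2\alpha+2\zeta+d)}$.

A large constant $a$ therefore gives $F(a)\le F(1)/2$. By convexity, $1-\pi_n\ge1/\{2(a-1)\}$. ∎

**Proof of Theorem 4.** For $v\in\mathcal E$, (4) and Condition 3 give
$$\|v\|_{-\zeta}\lesssim n^{-1/2}+K^{-(\alpha+d/2+\zeta)/d}\lesssim n^{-1/2}.$$
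Hence $s_{jk}\lesssim2^{j\zeta}/\sqrt n$. There are $O(n)$ coefficients with $j\le\bar j$. By Theorem 2 and a union bound, with probability tending to one,
$$|\hat h_{jk}-h_{0,jk}|\le2\sqrt{\log n}\;\hat s_{jk},\qquad\hat s_{jk}\lesssim2^{j\zeta}/\sqrt n\qquad(j\le\bar j). \tag{9}$$

(i) On this event, a retained coefficient has error at most $2\sqrt{\log n}\,\hat s_{jk}$, which is at most $|h_{0,jk}|$. A discarded coefficient has error $|h_{0,jk}|$, which is at most $6\sqrt{\log n}\,\hat s_{jk}$. Since $\sum_k|\psi_{jk}|\lesssim2^{jd/2}$,
$$\|\hat h^{\,T}-h_0\|_\infty\lesssim\sum_{j\le\bar j}\min\Big\{2^{-jp},\,2^{j(\zeta+d/2)}\sqrt{\log n/n}\Big\}+2^{-\bar jp}\lesssim\epsilon_n(p,\zeta).$$

(ii) Theorem 2 and a union bound under $\Gamma_y$ give $\hat c=O_P(\sqrt{\log n})$. With (9), this yields
$$\|H_j\|_\infty=O_P\big(2^{-jp}+2^{j(\zeta+d/2)}\sqrt{\log n/n}\big).$$
Take $2^j\asymp(n/\log n)^{1/(2p+2\zeta+d)}$, and use that $\hat j$ minimizes $\|H_j\|_\infty$.

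(iii) By Theorem 3(i), $h_0\in C_n$ with probability at least $1-\gamma-o(1)$. On that event, $|P_j(\hat h-h_0)|\le u_j$ for every $j\le\bar j$. By (3),
$$\|h_0-P_jh_0\|_\infty\le\Lambda\big(\|(P_{j+j_1}-P_j)\hat h\|_\infty+\|u_{j+j_1}\|_\infty\big).$$
Thus $|h_0-P_j\hat h|\le H_j$ for all admissible $j$ simultaneously, including $\hat j$. ∎

**Proof of Theorem 5.** (i) Take any sequence in $\mathcal P$. Since $Q(h_0)=O_P(K)$, we have $P(h_0\in\widehat\Theta)\to1$. Let
$$\omega_n'=\sup\{\|\delta\|:h\in\mathcal H,\ |M(h)|^2\le4L\}.$$
Passing to subsequences, it suffices to treat two cases.

Suppose first that $\omega_n'>r_n$. Choose a deterministic $h_n\in\mathcal H$ with $|M(h_n)|^2\le4L$ and $\|h_n-h_0\|>r_n$. Because $\mathbb E|\nu(h_n)|^2\le CK$, we have $Q(h_n)\le(4+o_P(1))L$. With probability tending to one, both $h_0$ and $h_n$ lie in $\widehat\Theta$. Then $C_n^*=\widehat\Theta$, which covers $h_0$.

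Suppose next that $\omega_n'\le r_n$. We claim that $\omega_n\le2r_n$. Otherwise some $h\in\mathcal H$ has $|A\delta|^2\le L$ and $\|\delta\|>2r_n$. By convexity, $h'=h_0+2r_n\delta/\|\delta\|$ lies in $\mathcal H$. Condition 2 gives
$$|M(h')|\le\sqrt L+C\sqrt n\,r_n^2\le2\sqrt L,$$
which contradicts $\omega_n'\le r_n$.

Hence $\omega_n\le2r_n$ and $\lambda_n\lesssim\sqrt n\,r_n^2$, so $\Delta_n\log n\to0$. Theorem 3(i) applies, and
$$P(h_0\notin C_n^*)\le P(h_0\notin\widehat\Theta)+P(h_0\notin C_n)\le\gamma+o(1).$$

(ii)–(iii) The bound on $\nu$ gives $\widehat\Theta\subset\{|M|^2\le6L\}$ with probability tending to one. Part (iii) follows from (4). In the mildly ill-posed setting, Proposition 1 with $6L$ in place of $L$ shows that this set has diameter $o(r_n)$, which proves (ii). ∎

**Proof of Theorem 6.** (i) Put $U=Y-h_0(X)$ and $\chi=\tanh U-\mathbb E[\tanh U\mid W]$. Because $U$ has a bounded density given $W$,
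$$\mathbb E[\chi\rho_0\mid W]=-\mathbb E\big[|\tanh U|\,|\rho_0|\mid W\big]\le-c.$$
Since $\|h_n-h_0\|_\infty\to0$, we also have $\mathbb E[\chi\rho_{h_n}\mid W]\le-c/2$ for large $n$. Define
$$a_n(W)=-\frac{m(W,h_n)}{\mathbb E[\chi\rho_{h_n}\mid W]},\qquad dP_n=(1+a_n\chi)\,dP.$$
Then $\sup|a_n|\to0$, and $P_n$ is a probability measure with the same law of $W$. By construction, $\mathbb E_{P_n}[\rho_{h_n}\mid W]=0$.

The conditional density under $P_n$ is $f\cdot(1+a_n\chi)/(1+a_n\mathbb E[\chi\mid X,W])$. As $\chi$ is bounded and Lipschitz in $y$, this density eventually obeys the bound $C_0$.

Moreover $\chi^2(P_n,P)\le4\|a_n\|_P^2\le Cc_0^2/n$. The laws of the two samples are therefore within $Cc_0$ in total variation. Under $P$, the interval contains both $\ell(h_0)$ and $\ell(h_n)$ with probability at least $1-2\gamma-Cc_0-o(1)$.

In the mildly ill-posed setting, take $v=V\ell/s(\ell)\in\mathcal E$ and $h_n=h_0+cv$. Then $\ell(v)=s(\ell)$. By (7) and interpolation, $\|v\|_\infty\to0$. Finally,
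$$\|m(\cdot,h_n)\|_P\lesssim c/\sqrt n+\omega_n^2=(c+o(1))/\sqrt n.$$

(ii) We embed a linear model by means of a flat conditional density, a device also used by Ai, Chen and Wu (2026). Let $R'=\sup_{\mathcal H}\|h\|_\infty$. Choose a smooth positive density $f_0$ that is constant on $[-2R',2R']$, has $\tau$-quantile zero, and has $f_0'$ and $(\log f_0)''$ bounded.

Under $P_h$, let $Y=Th(W)+\varepsilon$, where $\varepsilon\sim f_0$ is independent of $(X,W)$. For every $h'\in\mathcal H$,
$$m(W,h')=f_0(0)\,T(h'-h)(W).$$
So $h$ solves (1) and $D=f_0(0)T$. Conditions 1–3 hold with common constants. Condition 3.1 follows from parts 2 and 3 and the interpolation inequality in the proof of Proposition 1.

The Kullback–Leibler divergence between the samples under $P_h$ and $P_0$ is at most $Cn\|h\|_{-\zeta}^2$. As in Chen and Christensen (2018), take $2^j\asymp(n/\log n)^{1/(2p+2\zeta+d)}$. Consider the functions $c2^{-j(p+d/2)}\psi_{jk}$, over order $2^{jd}$ wavelets with disjoint supports.

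These functions lie in $\mathcal C^p(B)$ and satisfy Condition 4 for small $c$. They are separated in sup norm by a constant multiple of $\epsilon_n(p,\zeta)$. Their divergences are at most $Cc^2\log n$, while the logarithm of their number is of order $\log n$. For small $c$, Fano's inequality completes the proof. ∎
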